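\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\stage}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Paths of non-uniquely ergodic laminations]{Path connectivity of the set of non-uniquely ergodic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
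We show that the filling projective measured laminations which are not uniquely ergodic form a path connected set whenever the surface has complexity $\xi\geq 3$, and that this fails when $\xi=2$. More precisely, those with exactly $k$ ergodic measures form a path connected set for every $k<\xi$, whereas for $k=\xi$ each component is a single simplex of measures. The paths can be taken to have Hausdorff dimension one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background.}
A minimal foliation or lamination on a surface can carry several mutually singular transverse measures. Early examples are due to Veech and Keane \cite{Veech69,Keane}. The number of ergodic measures is bounded in terms of the topology of the surface \cite{Katok,Levitt}, and Gabai showed that the bound is attained \cite{Gabai}. Masur and Veech proved that non-unique ergodicity occurs only on a set of measure zero \cite{Masur,Veech82}, and much is now known about the Hausdorff dimension of this set \cite{MS,CM}.

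Far less is known about its topology. The usual examples are built from an infinite sequence of discrete choices, and each example can be deformed in an obvious way only inside its own simplex of measures. This leaves the problem of whether one can travel from one example to another without passing through a lamination that is uniquely ergodic or fails to fill. We determine on which surfaces this is possible, and also when it can be done without changing the number of ergodic measures.

\subsection{Main results.}
Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures. We assume throughout that its complexity $\xi=3g-3+p$ is at least $2$. Let $\PML$ be the sphere of projective measured laminations, and let $\EL$ be the space of ending laminations, that is, of supports of filling measured laminations.

The projective measures on $\lambda\in\EL$ form a simplex $\Delta(\lambda)\subset\PML$, whose vertices are the ergodic measures of $\lambda$. Let $\EL_k$ be the set of ending laminations with exactly $k$ ergodic measures, and set
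$$\cF_k=\bigcup_{\lambda\in\EL_k}\Delta(\lambda)\subset\PML.$$
These sets are empty for $k>\xi$. The set $\cF_1$ consists of the uniquely ergodic laminations.

\begin{theorem}\label{T:main}
The following hold.
\begin{itemize}
\item If $1\leq k<\xi$, then $\cF_k$ is path connected.
\item The connected components of $\cF_\xi$ are the simplices $\Delta(\lambda)$, $\lambda\in\EL_\xi$.
\item The non-uniquely ergodic locus $\cF_2\cup\cdots\cup\cF_\xi$ is path connected if $\xi\geq3$, and is disconnected if $\xi=2$.
\end{itemize}
\end{theorem}

Our paths keep track of all the ergodic measures at once, and they are as small as possible in the sense of dimension. Length and Hausdorff dimension refer to the piecewise linear structure on $\PML$.

\begin{theorem}\label{T:paths}
Let $1\leq k<\xi$, and let $\mu_0,\mu_1\in\PML$ be ergodic measures of any two ending laminations. Then there are paths
$$\alpha_1,\ldots,\alpha_k:[0,1]\to\PML$$
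from $\mu_0$ to $\mu_1$ with the following properties.
\begin{enumerate}
\item For $0<t<1$, the points $\alpha_1(t),\ldots,\alpha_k(t)$ are the $k$ ergodic measures of a lamination in $\EL_k$.
\item Each $\alpha_j$ has finite length on every compact subinterval of $(0,1)$. In particular its image has Hausdorff dimension at most one.
\end{enumerate}
\end{theorem}

After forgetting the measures we also get a local statement.

\begin{theorem}\label{T:EL}
If $1\leq k<\xi$, then $\EL_k$ is path connected and locally path connected. The space $\EL_\xi$ is totally disconnected.
\end{theorem}

\subsection{Previous results.}
Gabai proved that $\EL$ is path connected and locally path connected \cite{Gabai}. Earlier, for surfaces of large enough genus, Leininger and Schleimer had found a dense path connected set of filling measured laminations \cite{LS}. Their basic paths move a marked point or a branch point relative to a fixed foliation. If that foliation is not uniquely ergodic one gets paths of non-uniquely ergodic laminations, but the underlying foliation does not change along them.

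The closest work to ours is that of Chaika and Hensel. They proved that $\cF_1$ and its cobounded part are path connected and locally path connected if $g\geq5$, or if $g\geq2$ and $p\geq1$ \cite{CH}; see also \cite{CH2}. We know of no earlier result on the connectivity of the non-uniquely ergodic locus, or of $\cF_k$ or $\EL_k$ for $k\geq2$, and these sets are our main concern. For $k=1$, Theorem \ref{T:paths} adds a bound on the dimension of the paths and needs no assumption on the genus, although our paths are not claimed to be cobounded. It also implies that $\cF_1\cup\cdots\cup\cF_\xi$ is path connected, which was asked in \cite[Question 2]{CH} following Gabai.

\subsection{Structure of the proof.}
We begin with a sequence of $k$-tuples of disjoint curves, in which one curve changes at a time. This defines $k$ polygonal paths in $\PML$, and we show that an arbitrarily small perturbation turns them into paths of ergodic measures.

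For a single tuple, the idea of repeatedly replacing one curve by a projectively nearby curve disjoint from the others is due to Gabai \cite[Section 9]{Gabai}; see \cite{LLR,BLMR} for versions using Dehn twists. To do this along a whole path we need detours around each curve. These are provided by Wright's theorem on the connectivity of spheres in the curve graph, and, as in \cite{Wright}, we apply large Dehn twists to detours and to pentagons. Here a twisted pentagon serves to cut an edge in half with almost no increase in length. The main work is to make sure that no additional ergodic measures survive in the limit.

A separate argument is needed at the endpoints, because a path of curves converging to $\lambda$ in the curve graph may oscillate around $\Delta(\lambda)$ in $\PML$. We construct a path that converges to any prescribed vertex of $\Delta(\lambda)$. Finally, the case $k=\xi$ is a short deduction from known results.

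\subsection{Open questions.}
We do not control the length of our paths near their endpoints.

\begin{question}
For $k<\xi$, can any two points of $\cF_k$ be joined by a path of finite length in $\cF_k$?
\end{question}

The threshold in Theorem \ref{T:EL} suggests the following.

\begin{question}
Is $\EL_k$ always $(\xi-k-1)$-connected?
\end{question}

\section{Laminations, twists and detours}

\subsection{Coordinates.}
We refer to \cite{FLP,PH} for background on the space $\ML$ of compactly supported measured laminations and on the intersection number $i$. Curves are simple, closed, essential and non-peripheral. Two curves \emph{cross} if their intersection number is positive, and otherwise they are \emph{disjoint}.

Fix a finite filling set of curves $\Gamma$ for which the piecewise linear map
$$\ML\to\bR^\Gamma,\qquad \nu\mapsto (i(\nu,\gamma))_{\gamma\in\Gamma}$$
is injective. Set $\ell(\nu)=\sum_{\gamma\in\Gamma}i(\nu,\gamma)$, and identify $\PML$ with the image of $\{\ell=1\}$. Distances, lengths, neighborhoods and convex hulls are taken in $\bR^\Gamma$ with the $1$-norm. When a curve is regarded as a point of $\PML$ it is rescaled accordingly.

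If $i(\nu,\nu')=0$, then $\nu+\nu'$ is a measured lamination, and its coordinates are the sums of those of $\nu$ and $\nu'$. So the curves of a multicurve $\rho$ are linearly independent in $\bR^\Gamma$ and span an affine simplex $|\rho|\subset\PML$. Similarly each $\Delta(\lambda)$ is an affine simplex.

For a collection $A$ of curves or measured laminations, define the compact set
$$Z(A)=\{\nu\in\PML: i(\nu,\eta)=0\text{ for all }\eta\in A\}.$$
We use two standard facts. If $\nu$ is filling, meaning that $Z(\nu)$ contains no curve, then its support $\lambda$ is minimal and $Z(\nu)=\Delta(\lambda)$. If $\nu\neq 0$ is not filling, there is a curve $a(\nu)$ with
\begin{equation}\label{E:anu}
a(\nu)\in Z(\nu)\subset Z(a(\nu)),
\end{equation}
namely a closed leaf of $\nu$ or a boundary curve of the subsurface filled by a minimal component of $\nu$.

By a subsurface we mean a component $Y$ of the complement of a possibly empty multicurve. Curves and laminations in $Y$ are required to have no leaves parallel to $\partial Y$. They form a compact set $\PML(Y)\subset\PML$, which is empty if $Y$ is a pair of pants.

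\subsection{The curve graph.}
If $\xi(Y)\geq2$, then two curves in $Y$ cross exactly when their distance in the curve graph of $Y$ is at least $2$, and they fill $Y$ exactly when it is at least $3$. The curve graph is Gromov hyperbolic \cite{MM}, and its boundary is described as follows \cite{Klarreich,Ham}.

\begin{theorem}[Klarreich]\label{T:Klarreich}
The Gromov boundary of the curve graph of $S$ is $\EL$. A sequence of curves, or of supports of filling measured laminations, converges to $\lambda\in\EL$ if and only if the corresponding sequence in $\PML$ accumulates only in $\Delta(\lambda)$.
\end{theorem}

By \cite[Theorem 1.1]{Wright}, the union of any three consecutive spheres about a vertex of the curve graph is connected. We need only the following consequence.

\begin{theorem}[Wright]\label{T:Wright}
Suppose $\xi(Y)\geq2$. For every curve $a$ in $Y$ and every $r$, the curves at distance at least $r$ from $a$ span a connected subgraph of the curve graph of $Y$.
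\end{theorem}

The next lemma lets us reach this subgraph in one step when $r=3$.

\begin{lemma}\label{L:neighbor}
Let $a,b$ be distinct disjoint curves in $Y$, and let $W$ be the component of $Y-b$ containing $a$. If $x$ is a curve in $W$ such that $a$ and $x$ fill $W$, then there is a curve $y\neq x$ in $Y$, disjoint from $x$, such that $a$ and $y$ fill $Y$.
\end{lemma}

\begin{proof}
Let $V$ be the component of $Y-x$ containing $b$. It is not a pair of pants, so there are curves $y_n$ in $V$ converging to a lamination $\nu$ that fills $V$. If no $y_n$ fills $Y$ together with $a$, then by compactness there is some $\eta\in\PML(Y)\cap Z(a,\nu)$.

Since $i(\eta,\nu)=0$, we have $i(\eta,x)=0$, and any part of $\eta$ in $V$ has the same support as $\nu$. The curve $a$ crosses $x$, so it crosses this support. Hence no part of $\eta$ lies in $V$. On the other hand $\eta\in Z(a,x)$, so each component of $\eta$ is equal to $b$ or lies in a component of $Y-b$ other than $W$. All such components lie in $V$, a contradiction.
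\end{proof}

\begin{lemma}\label{L:pentagon}
Let $a,b$ be distinct disjoint curves in $Y$. There is a path $x,z,y$ in the curve graph of $Y$ such that $x$ crosses $a$ but not $b$, the curve $z$ crosses both, and $y$ crosses $b$ but not $a$.
\end{lemma}

\begin{proof}
Using an arc from $a$ to $b$, extend $\{a,b\}$ to a pants decomposition of $Y$ in which $a$ and $b$ lie on the boundary of a common pair of pants. Cutting along the other curves leaves a subsurface of complexity $2$ containing $a$ and $b$. Its curve graph is isomorphic to that of the five times punctured sphere \cite{Luo}, which has no triangles and in which every edge lies on a $5$-cycle. Take a $5$-cycle $a,b,x,z,y$.
\end{proof}

\subsection{Large twists.}
If $T=\prod T_a^{n_a}$ is a product of Dehn twists about disjoint curves, with all $n_a$ of the same sign, then
\begin{equation}\label{E:twist}
\Big|\,i(Tx,\gamma)-\sum_a |n_a|\,i(x,a)\,i(a,\gamma)\Big|\leq i(x,\gamma)
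\end{equation}
for all curves $x,\gamma$; see \cite[Proposition 3.4]{FM}. In particular, if $x$ crosses $a$ then $T_a^Nx\to a$ in $\PML$ as $|N|\to\infty$.

\begin{lemma}\label{L:limit}
Suppose $x$ crosses $a$. If $\nu$ is an accumulation point, as $N\to\infty$, of a sequence $\nu_N\in Z(T_a^Nx)$, then $\nu=sa+\nu'$ with $s\geq0$ and $i(\nu',a)=i(\nu',x)=0$.
\end{lemma}

\begin{proof}
By continuity $i(\nu,a)=0$, so $\nu=sa+\nu'$ with $\nu'$ supported in $S-a$. In a fixed hyperbolic metric, the geodesics $T_a^Nx$ converge in the Hausdorff topology to the union of $a$ and finitely many leaves spiralling onto $a$. These leaves represent the arcs of $x-a$ in $S-a$. Every leaf of $\nu$ is a limit of leaves of the $\nu_N$, and transverse intersections persist under small perturbations. So no leaf of $\nu'$ crosses a spiralling leaf, which gives $i(\nu',x)=0$.
\end{proof}

\section{The key propositions}

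We now state two propositions and deduce the theorems from them. Their proofs occupy Sections \ref{S:perturb} and \ref{S:approach}. Except in Section \ref{SS:top}, we fix $k$ with $1\leq k<\xi$.

\subsection{Galleries.}

\begin{definition}
A \emph{frame} is an ordered $k$-tuple of distinct disjoint curves. Two frames are related by a \emph{step of color $j$} if they agree except in position $j$, and their $j$-th curves are distinct, disjoint, and contained in the same component of the complement of the other $k-1$ curves. These two curves are the \emph{moving curves} of the step, and the distance between them in $\PML$ is its \emph{length}.
\end{definition}

We use the same symbol for a step and for the multicurve formed by its $k+1$ curves.

\begin{definition}
A \emph{gallery} is a sequence of frames $(\tau_s)_{s\in\bZ}$, each related to the next by a step, such that every color occurs infinitely often in both directions. It comes with strictly increasing times $t_s$ tending to $\pm\infty$ as $s\to\pm\infty$. Its \emph{path} is the map $\beta:\bR\to\PML^k$ that sends $t_s$ to $\tau_s$ and is affine on each $[t_s,t_{s+1}]$.
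\end{definition}

The assumption $k<\xi$ is what allows galleries to exist.

\begin{lemma}\label{L:gallery}
Let $(c_n)_{n\in\bZ}$ be a path in the curve graph that leaves every bounded set in both directions. Then there is a gallery $(\tau_s)$ such that every curve of $\tau_s$ is disjoint from some $c_{n(s)}$, where $n(s)\to\pm\infty$ as $s\to\pm\infty$.
\end{lemma}

\begin{proof}
Choose pants decompositions $P_n\supset\{c_n,c_{n+1}\}$. By connectivity of pants graphs \cite{HT}, applied to the components of $S-c_n$, we can pass from $P_{n-1}$ to $P_n$ by replacing one curve at a time while keeping $c_n$. This gives a bi-infinite sequence of pants decompositions. We start with a frame contained in $P_0$ and carry it along this sequence in both directions.

Suppose the current frame $\tau$ is contained in the pants decomposition $P$, and that the next curve to be removed from $P$ is some $a\in\tau$. Call two curves of $P$ neighbors if they lie on the boundary of a common pair of pants. Since $S$ is connected and $k<\xi$, there is a chain of neighbors $a=a_0,\ldots,a_r$ with $a_r\notin\tau$. Take a shortest one. Replace $a_{r-1}$ by $a_r$, then $a_{r-2}$ by $a_{r-1}$, and so on. Each replacement is a step, and the final frame lies in $P-\{a\}$.

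The curves of the resulting frames leave every bounded set, so each color occurs infinitely often in both directions.
\end{proof}

\subsection{The statements.}

\begin{proposition}\label{P:perturb}
Let $\beta$ be the path of a gallery, and let $\epsilon>0$. There is a continuous map $\alpha=(\alpha_1,\ldots,\alpha_k):\bR\to\PML^k$ such that
\begin{enumerate}
\item $\alpha-\beta$ has total variation at most $\epsilon$ and tends to $0$ at $\pm\infty$, and
\item for every $t$, the points $\alpha_1(t),\ldots,\alpha_k(t)$ are the $k$ ergodic measures of a lamination in $\EL_k$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:approach}
Let $\mu$ be an ergodic measure of an ending lamination. There is a path $c_0,c_1,\ldots$ in the curve graph such that $c_n'\to\mu$ in $\PML$ for every choice of curves $c_n'$ disjoint from $c_n$.
\end{proposition}

\subsection{Fewer than $\xi$ ergodic measures.}

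\begin{proof}[Proof of Theorem \ref{T:paths}]
Apply Proposition \ref{P:approach} to $\mu_0$ and to $\mu_1$, and join the initial vertices of the two paths. By Theorem \ref{T:Klarreich} the resulting bi-infinite path leaves every bounded set, so Lemma \ref{L:gallery} gives a gallery. Every coordinate of its path $\beta$ tends to $\mu_0$ at $-\infty$ and to $\mu_1$ at $+\infty$, and has finite length on compact intervals. The map $\alpha$ given by Proposition \ref{P:perturb} inherits these properties. Now identify $[-\infty,\infty]$ with $[0,1]$.
\end{proof}

\begin{proof}[Proof of the path connectivity statements in Theorem \ref{T:main}]
Any point of $\Delta(\lambda)$ is joined to a vertex of $\Delta(\lambda)$ by a segment in $\Delta(\lambda)$. So Theorem \ref{T:paths} shows that $\cF_k$ is path connected. If $\xi\geq3$ we may take $k=2$, and the same argument joins any two points of $\cF_2\cup\cdots\cup\cF_\xi$ inside that set.
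\end{proof}

\begin{proof}[Proof of Theorem \ref{T:EL} for $k<\xi$]
Join distinct points $\lambda,\lambda'\in\EL_k$ by a bi-infinite path in the curve graph that is a quasi-geodesic, with constants depending only on $S$. Apply Lemma \ref{L:gallery} and Proposition \ref{P:perturb}. By Theorem \ref{T:Klarreich} and convexity of the simplices, $\alpha_1$ accumulates only in $\Delta(\lambda)$ at one end and only in $\Delta(\lambda')$ at the other. So the supports of the $\alpha_1(t)$ extend to a path from $\lambda$ to $\lambda'$ in $\EL_k$.

Now suppose $\lambda_n\to\lambda$ in $\EL_k$ with $\lambda_n\neq\lambda$, and carry out this construction for $\lambda,\lambda_n$ with $\epsilon=1/n$. By hyperbolicity, any sequence of curves whose $n$-th term is within distance $1$ of the $n$-th quasi-geodesic converges to $\lambda$. Hence any sequence whose $n$-th term lies on the $n$-th path $\alpha_1$ accumulates only in $\Delta(\lambda)$. So every neighborhood of $\lambda$ contains the path from $\lambda$ to $\lambda_n$ for all large $n$. Since $\EL$ is metrizable, it follows that path components of open subsets of $\EL_k$ are open.
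\end{proof}

\subsection{Exactly $\xi$ ergodic measures.}\label{SS:top}
We use the following refinement of Katok's bound, for which see \cite{BCH}. If $\lambda\in\EL$ is orientable, it has at most $g$ ergodic measures. Otherwise it has at most $g-1+n_{\mathrm{odd}}/2$, where $n_{\mathrm{odd}}$ is the number of complementary regions with an odd number of sides.

\begin{lemma}\label{L:maximal}
No $\lambda\in\EL_\xi$ is properly contained in a compact geodesic lamination.
\end{lemma}

\begin{proof}
Since $g<\xi$, the lamination $\lambda$ is not orientable. It has $p$ punctured complementary regions, each with at least one side, and some number $u$ of unpunctured regions, each with at least three sides. The sum over all regions of the number of sides minus $2$ is $4g-4$. So $u\leq4g-4+p$, and
$$\xi\leq g-1+\tfrac12(u+p)\leq 3g-3+p.$$
Equality forces every region to be a triangle or a once punctured monogon.
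\end{proof}

\begin{proof}[Proof of the remaining statements in Theorems \ref{T:main} and \ref{T:EL}]
If $\mu_n\to\mu$ in $\PML$, then every Hausdorff limit of the supports of the $\mu_n$ is a compact geodesic lamination containing the support of $\mu$. By Lemma \ref{L:maximal}, the support is therefore continuous in the Hausdorff topology on $\cF_\xi$. By Theorem \ref{T:Klarreich} the same holds on $\EL_\xi$. The space of geodesic laminations with the Hausdorff topology is totally disconnected \cite[Corollary 2]{ZB}. So $\EL_\xi$ is totally disconnected, and the components of $\cF_\xi$ are its simplices.

Finally, $\EL_\xi$ is non-empty \cite[Section 9]{Gabai} and invariant under the mapping class group, so it has more than one point. In particular $\cF_2$ is disconnected when $\xi=2$.
\end{proof}

\section{Perturbing a gallery}\label{S:perturb}

In this section we prove Proposition \ref{P:perturb}. We introduce two operations on galleries. Each changes the path only on a compact interval, and each is \emph{small}, in the sense that the difference between the old and new paths can be given arbitrarily small total variation.

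\subsection{Pushing a run.}
A \emph{run of color $j$} is the sequence of frames $\tau_1,\ldots,\tau_r$ between two consecutive steps of color $j$. These frames share their $j$-th curve, which we call $a$. We write $\tau_i[y]$ for the result of replacing $a$ by $y$ in $\tau_i$. Let $\sigma_{i-1}$ and $\sigma_i$ be the steps before and after $\tau_i$, and define
\begin{itemize}
\item $Y_i$ to be the component of $S-(\tau_i-\{a\})$ containing $a$, for $1\leq i\leq r$,
\item $W_i$ to be the component of $S-(\sigma_i-\{a\})$ containing $a$, for $0\leq i\leq r$.
\end{itemize}
If $b$ is the curve of $\sigma_i$ that is not in $\tau_i$, then either $b$ is not a curve in $Y_i$ and $W_i=Y_i$, or $W_i$ is a component of $Y_i-b$. The same holds for $\sigma_{i-1}$ and $W_{i-1}$. In particular, if $\xi(Y_i)=1$ then $W_{i-1}=W_i=Y_i$.

For each $i$ choose a mapping class $f_i$ supported in $W_i$ such that $a$ and $x_i=f_i(a)$ fill $W_i$; a large power of a pseudo-Anosov map will do. Make the same choice for equal subsurfaces $W_i$. Next choose a \emph{detour} from $x_{i-1}$ to $x_i$ in $Y_i$ as follows.
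\begin{itemize}
\item If $\xi(Y_i)=1$, then $x_{i-1}=x_i$, and the detour is this single curve.
\item If $\xi(Y_i)\geq2$, the detour is a path in the curve graph of $Y_i$ with at least one interior vertex, such that every interior vertex fills $Y_i$ together with $a$. Such a path exists by Lemma \ref{L:neighbor} and Theorem \ref{T:Wright}.
\end{itemize}

To \emph{push} the run is to replace each $\tau_i$ by the sequence of frames $\tau_i[T_a^Ny]$, where $y$ runs through the $i$-th detour and $N$ is large. We call these frames the \emph{descendants} of $\tau_i$.

The result is a gallery. Indeed, consecutive descendants of $\tau_i$ are related by a step of color $j$, which we call a \emph{new step}. The step $\sigma_i$ is replaced by its image under $T_a^Nf_i$, a mapping class that fixes every curve of $\sigma_i$ other than $a$. We call this image a \emph{surviving step}.

To assign times, first reparametrize the old path so that it pauses at each $\tau_i$ that has several descendants, for a short interval containing the time of $\tau_i$. Spread the descendants evenly over this interval. Every curve $y$ of a detour crosses $a$, so $T_a^Ny\to a$. Hence as $N\to\infty$ the new path converges to the paused path at each of finitely many fixed breakpoints, and so in total variation. Since the pauses can be arbitrarily short, pushing is a small operation. Note that the lengths of the new steps tend to zero, and that the lengths of the surviving steps tend to their old values.

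\subsection{Halving a step.}

\begin{lemma}\label{L:halve}
Given a step of a gallery, there is a small operation which replaces it by two steps, each having length arbitrarily close to half of its length. The lengths of the other old steps change arbitrarily little, and all other steps created are arbitrarily short.
\end{lemma}

\begin{proof}
Say the step has color $j$ and goes from $\tau$ to $\tau[b]$, and let $a$ be the $j$-th curve of $\tau$. The curves $a$ and $b$ lie in one component $Y$ of the complement of the other $k-1$ curves, and $\xi(Y)\geq2$. Let $x,z,y$ be as in Lemma \ref{L:pentagon}, and set
$$T=T_a^PT_b^Q,\qquad P=N\,i(z,b)\,\ell(b),\qquad Q=N\,i(z,a)\,\ell(a).$$
Then $Tx=T_a^Px$ and $Ty=T_b^Qy$. By \eqref{E:twist}, as $N\to\infty$ the curves $Tx$, $Tz$, $Ty$ converge respectively to $a$, to the midpoint of the segment from $a$ to $b$, and to $b$.

Push the run of color $j$ that ends at $\tau$, using the exponent $P$, with one modification: take the last detour to be any path from $x_{r-1}$ to $x$ through curves in $Y$ that cross $a$. Theorem \ref{T:Wright} provides such a path. Symmetrically, push the run that begins at $\tau[b]$, using the exponent $Q$ and a first detour that begins at $y$. The first run now ends at $\tau[Tx]$ and the second begins at $\tau[Ty]$. Insert $\tau[Tz]$ between them, halfway in time. The result is a gallery, and the remaining claims follow as they did for pushing.
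\end{proof}

\subsection{Thin multicurves.}
For a frame $\tau$, the set $Z(\tau)$ is the join of $|\tau|$ with the sets $\PML(V)$, where $V$ ranges over the components of $S-\tau$. These sets are the source of unwanted measures in the limit, so we want to bring them close to $|\tau|$.

\begin{definition}
A multicurve $\rho$ is \emph{$\delta$-thin at} a curve $c\in\rho$ if $\PML(V)$ lies in the open $\delta$-neighborhood of $|\rho|$ for every component $V$ of $S-\rho$ adjacent to $c$.
\end{definition}

\begin{lemma}\label{L:thin}
Fix $\delta>0$. When a run of color $j$ is pushed with $N$ large enough, the following hold.
\begin{enumerate}
\item\label{thin:old} The surviving step that replaces $\sigma_i$ is $\delta$-thin at $T_a^Nx_i$, and at every other curve at which $\sigma_i$ was $\delta$-thin.
\item\label{thin:new} Every new step is $\delta$-thin at both of its moving curves.
\item\label{thin:frame} Suppose $\sigma_{i-1}$ and $\sigma_i$ have length less than $\delta$ and are $\delta$-thin at their moving curves. Then every descendant of $\tau_i$ is $2\delta$-thin at its $j$-th curve, and at every other curve at which $\tau_i$ was $2\delta$-thin.
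\end{enumerate}
\end{lemma}

\begin{proof}
As $N\to\infty$, the simplex of the surviving step converges to $|\sigma_i|$. The complementary components outside $W_i$ are unchanged and are not adjacent to $T_a^Nx_i$. If one of them satisfied the open condition in the definition of thinness, it still does for large $N$. The components inside $W_i$ carry only laminations in $\PML(W_i)\cap Z(T_a^Nx_i)$. Since $a$ and $x_i$ fill $W_i$, Lemma \ref{L:limit} shows that this set converges to $\{a\}$. This proves \eqref{thin:old}.

One of the moving curves of a new step is $T_a^Ny$, where $a$ and $y$ fill $Y_i$. The components adjacent to the moving curves lie in $Y_i$, and $\PML(Y_i)\cap Z(T_a^Ny)$ converges to $\{a\}$. This proves \eqref{thin:new}.

For \eqref{thin:frame}, consider a descendant $\tau_i[T_a^Ny]$. The components outside $Y_i$ are unchanged and are handled as before. So it suffices to show that every accumulation point $\nu$ of the sets $\PML(Y_i)\cap Z(T_a^Ny)$ is at distance less than $2\delta$ from $|\tau_i|$. By Lemma \ref{L:limit}, $\nu=sa+\nu'$, where $\nu'$ is a lamination in $Y_i$ that crosses neither $a$ nor $y$.

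If $a$ and $y$ fill $Y_i$, then $\nu=a$. Otherwise $y$ is an endpoint of the detour, say $y=x_i$, and $W_i$ is a component of $Y_i-b$, where $b$ is the curve of $\sigma_i$ not in $\tau_i$. As $a$ and $y$ fill $W_i$, the lamination $\nu'$ is the sum of a multiple of $b$ and a lamination in the other component $V$ of $Y_i-b$, if there is one. This $V$ is a component of $S-\sigma_i$ adjacent to the moving curve $b$. The open $\delta$-neighborhood of $|\sigma_i|$ is convex and contains $a$, $b$ and $\PML(V)$, so it contains $\nu$. Since $\sigma_i$ has length less than $\delta$, every point of $|\sigma_i|$ is within $\delta$ of $|\tau_i|$, and we are done.
\end{proof}

\subsection{The proof.}
Fix an enumeration of the curves on $S$. Let $\cO_n$ be the set of continuous maps $\alpha:\bR\to\PML^k$ such that, for all $t\in[-n,n]$,
\begin{enumerate}
\item[(a)] the points $\alpha_1(t),\ldots,\alpha_k(t)$ are affinely independent,
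\item[(b)] none of them is among the first $n$ curves, and
\item[(c)] $Z(\alpha_1(t),\ldots,\alpha_k(t))$ lies in the open $1/n$-neighborhood of their convex hull.
\end{enumerate}
Since $i$ is continuous and $[-n,n]\times\PML$ is compact, $\cO_n$ is open in the uniform topology.

\begin{lemma}\label{L:dense}
Every gallery can be changed by finitely many small operations into a gallery whose path lies in $\cO_n$.
\end{lemma}

\begin{proof}
Set $\delta=1/(3n)$. Choose a finite segment of the gallery whose times span an interval containing $[-n,n]$, and call its frames \emph{active}. After each operation, descendants of active frames are active, and so is the middle frame inserted by a halving. A step is active if at least one of its two frames is. We will only halve active steps, so the active frames always form a finite segment whose times span an interval containing $[-n,n]$. We proceed in three stages, taking $N$ sufficiently large in each operation.

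\stage{Stage 1: Short steps.} Define the rank of a step to be the least $d\geq0$ such that its length is less than $(3/2)^d\delta$. Lemma \ref{L:halve} replaces an active step of positive rank by two steps of smaller rank. It does not raise the rank of other old steps, and the other steps it creates have rank $0$. So after finitely many halvings all active steps have length less than $\delta$. Later pushes preserve this.

\stage{Stage 2: Thin steps.} For $j=1,\ldots,k$ in turn, push one after another each of the finitely many runs of color $j$ that are next to an active step of color $j$ when the turn of $j$ begins. Both moving curves of each such step get replaced. By parts \eqref{thin:old} and \eqref{thin:new} of Lemma \ref{L:thin}, at the end every active step is $\delta$-thin at both of its moving curves. Later pushes preserve this too.

\stage{Stage 3: Thin frames.} For $j=1,\ldots,k$ in turn, push one after another each run of color $j$ that contains an active frame when the turn of $j$ begins. Part \eqref{thin:frame} of Lemma \ref{L:thin} applies to every active frame in these runs. So at the end every active frame is $2\delta$-thin at all of its curves. Each of these curves has the form $T_a^Ny$ with $y$ crossing $a$, so we can also ensure that it is not among the first $n$ curves.

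\medskip
Let $\beta$ be the path of the final gallery, and let $t\in[-n,n]$. Condition (a) holds because the $k+1$ curves of a step are linearly independent. Condition (b) holds because no interior point of the segment between two disjoint curves is a curve. For (c), write $\beta(t)=(1-u)\tau+u\tau'$ for consecutive active frames $\tau,\tau'$, labelled so that $u<1$. Then $Z(\beta(t))\subset Z(\tau)$. Every component of $S-\tau$ is adjacent to a curve of $\tau$, so by convexity $Z(\tau)$ lies in the open $2\delta$-neighborhood of $|\tau|$. Finally, $|\tau|$ is within $\delta$ of the convex hull of $\beta_1(t),\ldots,\beta_k(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:perturb}]
Starting from $\beta^0=\beta$, use Lemma \ref{L:dense} to construct paths of galleries $\beta^n\in\cO_n$ with $\beta^n-\beta^{n-1}$ compactly supported. Having chosen $\beta^n$, pick $\epsilon_n>0$ so that the closed uniform ball of radius $\epsilon_n$ about $\beta^n$ lies in $\cO_n$. We require the total variation of $\beta^n-\beta^{n-1}$ to be at most
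$$2^{-n}\min(\epsilon,\epsilon_1,\ldots,\epsilon_{n-1}).$$
Then the $\beta^n$ converge uniformly to a map $\alpha$ which satisfies the first conclusion and lies in every $\cO_n$.

Fix $t$. By continuity the $\alpha_j(t)$ have pairwise intersection number zero, so their sum $\mu$ is a measured lamination. By (c), $Z(\mu)$ is exactly the convex hull of the $\alpha_j(t)$. If this hull contained a curve, that curve would be a convex combination of the measured laminations $\alpha_j(t)$, and so equal to one of them. This is excluded by (b). Hence $\mu$ is filling, and the convex hull is the simplex of measures on its support. By (a), the vertices of this simplex are the $k$ points $\alpha_j(t)$.
\end{proof}

\section{Approaching an ergodic measure}\label{S:approach}

In this section we prove Proposition \ref{P:approach}. Fix an ergodic measure $\mu$ of an ending lamination $\lambda$. We first find a path in the mapping class group $\Mod(S)$ that tends to $\mu$, and then use it to translate suitable paths of curves. Chaika and Hensel use translates in a similar way to approach uniquely ergodic laminations \cite{CH}. In our setting the path in $\Mod(S)$ has to be chosen so as to single out $\mu$ from the rest of $\Delta(\lambda)$.

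\subsection{A consequence of ergodicity.}
Fix a complete hyperbolic metric of finite area on $S$, and represent curves by geodesics. Its length function $L$ on $\ML$ is comparable to $\ell$. A geodesic segment or a measured lamination $\nu$ determines a measure $m_\nu$ on the projectivized tangent bundle, using arc length along leaves, and its mass $|m_\nu|$ is the length of $\nu$. On $\ML$ this assignment is continuous and injective \cite{Bonahon}, and all the measures obtained are supported in one compact set.

We say that a sequence of measures $M_n$ \emph{tends to $\mu$} if $M_n/|M_n|$ converges weakly to $m_\mu/|m_\mu|$. For curves this agrees with convergence in $\PML$.

\begin{lemma}\label{L:dominate}
Suppose $M_n$ tends to $\mu$, and let $c_n$ be curves with $L(c_n)\geq\delta|M_n|$ for some fixed $\delta>0$. Suppose $c_n$ is homotopic to a concatenation of $K_n=o(|M_n|)$ geodesic segments, and that the sum of the measures of these segments is at most $M_n$ plus a measure of mass $o(|M_n|)$. Then $c_n\to\mu$.
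\end{lemma}

\begin{proof}
Lift the concatenation to the hyperbolic plane and project it orthogonally to the corresponding axis of $c_n$. The projections of the $K_n$ segments cover a fundamental domain of the axis, and projection does not increase length. Given $\epsilon>0$, there is a constant $C$ such that each segment is $\epsilon$-close to its projection in position and direction, except over the $C$-neighborhood of the two ends of the projection. So if $\phi\geq0$ is continuous and compactly supported, with modulus of continuity $\omega$, then
$$\int\phi\,dm_{c_n}\leq\int\phi\,dM_n+\omega(\epsilon)L(c_n)+\big(2CK_n+o(|M_n|)\big)\sup\phi.$$
Divide by $L(c_n)$, let $n\to\infty$, and then let $\epsilon\to0$. For every accumulation point $\nu$ of the $c_n$ in $\PML$, we find that $m_\nu$ is at most a constant times $m_\mu$. Thus $\nu$ is a transverse measure on $\lambda$ dominated by a multiple of $\mu$, and ergodicity gives $\nu=\mu$.
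\end{proof}

\subsection{A path in the mapping class group.}
For $h\in\Mod(S)$, define
$$m_h=\sum_{\gamma\in\Gamma}m_{h\gamma},\qquad \|h\|=|m_h|.$$
We say that $h_n$ tends to $\mu$ if $m_{h_n}$ does; this forces $\|h_n\|\to\infty$. We write $\lesssim$, $\gtrsim$ and $\asymp$ for comparisons up to a uniform positive factor. We have $\|h\|\asymp\sum_{\gamma\in\Gamma}\ell(h^{-1}\gamma)$, and compactness of $\PML$ gives $i(\nu,\eta)\lesssim\ell(\nu)\ell(\eta)$. Therefore
\begin{equation}\label{E:norm}
L(h\nu)\asymp\sum_{\gamma\in\Gamma}i(\nu,h^{-1}\gamma)\lesssim\|h\|\,\ell(\nu).
\end{equation}

\begin{lemma}\label{L:switch}
Let $v_n$ and $w_n$ be curves converging to $\mu$, with $i(v_n,w_n)$ bounded. Then there are $g_n\in\Mod(S)$ with the following properties.
\begin{enumerate}
\item\label{switch:finite} The curves $g_n^{-1}v_n$ and $g_n^{-1}w_n$ range over a finite set.
\item\label{switch:half} There are sets $I_n\in\{\bZ_{\geq0},\bZ_{\leq0}\}$ such that $T_{v_n}^{N_n}g_n$ tends to $\mu$ for every choice of $N_n\in I_n$. The same holds for $w_n$, possibly with different sets $I_n$.
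\item\label{switch:full} If $v_n=w_n$ for all $n$, then $T_{v_n}^{N_n}g_n$ tends to $\mu$ for every choice of $N_n\in\bZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $L_n=L(v_n)+L(w_n)$, so $L_n\to\infty$. The complementary regions of the geodesic graph $\Gamma\cup v_n\cup w_n$ are discs and once punctured discs. Delete edges not contained in $v_n\cup w_n$ one at a time, discarding isolated vertices, for as long as this stays true. Call the result $G_n$.

The graph $G_n$ has no vertex of valence one. If two different regions share an edge not in $v_n\cup w_n$, then both are punctured. Since $S-(v_n\cup w_n)$ has boundedly many components, $G_n$ has boundedly many regions, and so it has bounded first Betti number. Its corners of valence two are crossing points of $\Gamma$. So, after forgetting the other vertices of valence two, $G_n$ has boundedly many edges. Each edge is an arc of $v_n$, an arc of $w_n$, or a geodesic segment of bounded length.

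Up to the action of $\Mod(S)$ there are finitely many filling graphs of bounded size. Choose $g_n$ so that $g_n^{-1}G_n$ ranges over a finite list. Then \eqref{switch:finite} holds, and each curve of $g_n\Gamma$ is homotopic to a loop with boundedly many edges in $G_n$. Together with \eqref{E:norm}, this gives $\|g_n\|\asymp L_n$.

For $\gamma\in\Gamma$, the curve $g_n\gamma$ crosses $v_n$ boundedly many times. So $T_{v_n}^Ng_n\gamma$ is homotopic to a concatenation of boundedly many edges of $G_n$ and boundedly many segments that wind $|N|$ times around $v_n$. Up to a measure of bounded mass, the sum of the measures of these segments is at most
$$M_{n,N}=C\big((|N|+1)m_{v_n}+m_{w_n}\big)$$
for a fixed $C$. For any $N_n$ the measures $M_{n,N_n}$ tend to $\mu$. Suppose that
\begin{equation}\label{E:long}
\|T_{v_n}^{N_n}g_n\|\gtrsim|M_{n,N_n}|.
\end{equation}
After passing to a subsequence, each curve $T_{v_n}^{N_n}g_n\gamma$ either has length $o(|M_{n,N_n}|)$ or converges to $\mu$ by Lemma \ref{L:dominate}. So \eqref{E:long} implies that $T_{v_n}^{N_n}g_n$ tends to $\mu$.

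Some curve of $g_n\Gamma$ crosses $v_n$, so \eqref{E:twist} gives
$$|N|\,L(v_n)\lesssim\|T_{v_n}^Ng_n\|+L_n.$$
Thus \eqref{E:long} holds as soon as $\|T_{v_n}^{N_n}g_n\|\gtrsim L_n$. Hyperbolic length is convex along twist deformations \cite{Kerckhoff}, so $N\mapsto\|T_{v_n}^Ng_n\|$ is convex. It is therefore at least $\|g_n\|\asymp L_n$ on one of the two half-lines. This and the symmetric argument for $w_n$ prove \eqref{switch:half}. If $v_n=w_n$, then \eqref{E:norm} with $h=T_{v_n}^Ng_n$ and $\nu=g_n^{-1}v_n$ gives the required bound for all $N$, which proves \eqref{switch:full}.
\end{proof}

\begin{lemma}\label{L:ModPath}
There is a sequence $h_s\in\Mod(S)$ tending to $\mu$ such that the elements $h_s^{-1}h_{s+1}$ range over a finite set.
\end{lemma}

\begin{proof}
We first find curves $v_n\to\mu$ with $i(v_n,v_{n+1})$ bounded. Unzipping a train track neighborhood of $\lambda$ further and further gives train tracks $\theta_0,\theta_1,\ldots$ carrying $\lambda$, each obtained from the previous one by a split or a shift \cite[Chapter 2]{PH}. In the weight coordinates of $\theta_0$, their polytopes of projective measures are convex and nested. A lamination carried by every $\theta_n$ follows only those finite train paths of $\theta_0$ that $\lambda$ follows, so the intersection of the polytopes is $\Delta(\lambda)$. Choose an affine function whose maximum on $\Delta(\lambda)$ is attained only at the vertex $\mu$, and let $v_n$ be a vertex of the $n$-th polytope at which it is maximal. Then $v_n\to\mu$. Each $v_n$ is a vertex cycle of $\theta_n$, so it is a curve, and $i(v_n,v_{n+1})$ is bounded.

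Apply Lemma \ref{L:switch} to the pairs $(v_n,v_{n+1})$ to get elements $g_n$, and to the pairs $(v_n,v_n)$ to get elements $e_n$. Write $T=T_{v_n}$, and let $g'$ be either $g_{n-1}$ or $g_n$. Choose a path $g'=u_0,\ldots,u_q=e_n$ in a fixed Cayley graph of $\Mod(S)$, and consider the sequence
$$g',\ T^{\pm1}g',\ \ldots,\ T^Ng'=T^Nu_0,\ T^Nu_1,\ \ldots,\ T^Nu_q=T^Ne_n,\ \ldots,\ T^{\pm1}e_n,\ e_n,$$
where $N$ lies in the half-line that Lemma \ref{L:switch} associates to $g'$ and $v_n$. As $|N|\to\infty$, the normalized measure of each $T^Nu_i$ converges to that of $v_n$. Fix a metric for the weak topology, and choose $N$ so that each of these measures is within $1/n$ of that of $v_n$.

Concatenating these sequences and their reverses gives a sequence that passes through $g_0,e_1,g_1,e_2,\ldots$ in order. It tends to $\mu$ by the choice of $N$ and parts \eqref{switch:half} and \eqref{switch:full} of Lemma \ref{L:switch}. Consecutive terms differ on the right by a generator, or by a Dehn twist about one of the finitely many curves in part \eqref{switch:finite}.
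\end{proof}

\subsection{The proof.}
For a curve $y$, let $B(y)$ be the closure in $\PML$ of the set of curves at distance at most $2$ from $y$.

\begin{lemma}\label{L:two}
If $y^1$ and $y^2$ are curves at distance at least $7$, then for every non-zero $\eta\in\ML$ the set $Z(\eta)$ misses $B(y^1)$ or $B(y^2)$.
\end{lemma}

\begin{proof}
Suppose $\nu\in B(y)\cap Z(\eta)$. By compactness there is some $\nu'\in Z(y)$ with $i(\nu',\nu)=0$. Consecutive terms of $y,\nu',\nu,\eta$ have intersection number zero, so none of them is filling. By \eqref{E:anu}, consecutive terms of $y,a(\nu'),a(\nu),a(\eta)$ are disjoint. So $y$ is within distance $3$ of $a(\eta)$, and this cannot hold for both $y^1$ and $y^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:approach}]
Let $h_s$ be as in Lemma \ref{L:ModPath}, and define functions on $\PML$ by
$$\phi_s(\nu)=\frac{\ell(h_s\nu)}{\|h_s\|}=\sum_{\gamma\in\Gamma}i\Big(\nu,\frac{h_s^{-1}\gamma}{\|h_s\|}\Big).$$
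The laminations $h_s^{-1}\gamma/\|h_s\|$ have total $\ell$-norm comparable to $1$, and their pairwise intersection numbers tend to zero. So every subsequence of $(\phi_s)$ has a further subsequence that converges uniformly to $i(\cdot,\eta)$, for some non-zero $\eta\in\ML$.

Fix $y^1,y^2$ as in Lemma \ref{L:two}, and choose $y_s\in\{y^1,y^2\}$ to maximize the minimum of $\phi_s$ on $B(y_s)$. By that lemma and the previous paragraph, these minima are bounded away from zero. Set $y_s'=h_s^{-1}h_{s+1}y_{s+1}$. Since $h_s^{-1}h_{s+1}$ ranges over a finite set, so does $y_s'$, and the minimum of $\phi_s$ on $B(y_s')$ is also bounded away from zero.

Define the \emph{margin} of a path from $y_s$ to $y_s'$ in the curve graph to be the minimum of $\phi_s$ on the union of the sets $Z(z)$, as $z$ ranges over its vertices. Choose such a path $\pi_s$ whose margin is at least half of the supremum of all margins. We claim that the margins of the $\pi_s$ are bounded away from zero.

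Otherwise, pass to a subsequence on which they tend to zero, on which $y_s=y$ and $y_s'=y'$ are constant, and on which $\phi_s\to i(\cdot,\eta)$. Then $Z(\eta)$ misses $B(y)$ and $B(y')$. For a contradiction it suffices to find one path from $y$ to $y'$ all of whose vertices $z$ satisfy $Z(z)\cap Z(\eta)=\emptyset$. If $\eta$ is filling, any path will do. If not, then $a(\eta)\in Z(\eta)$ is at distance at least $3$ from $y$ and from $y'$. Theorem \ref{T:Wright} gives a path from $y$ to $y'$ whose vertices $z$ are all at distance at least $3$ from $a(\eta)$. For these, $Z(z)\cap Z(\eta)\subset Z(z,a(\eta))=\emptyset$. This proves the claim.

The path $h_s\pi_s$ goes from $h_sy_s$ to $h_{s+1}y_{s+1}$. Let $c_0,c_1,\ldots$ be the concatenation of these paths. A curve disjoint from a vertex of $h_s\pi_s$ has the form $h_sx$, where $x$ is a curve disjoint from a vertex of $\pi_s$. By the claim,
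$$L(h_sx)\gtrsim\|h_s\|\,\ell(x).$$
The geodesic $h_sx$ crosses the geodesics of $h_s\Gamma$ a total of $\ell(x)$ times. These geodesics form a graph with boundedly many edges, whose complementary regions are discs and once punctured discs. Pushing each arc of $h_sx$ into the boundary of its region, we see that $h_sx$ is homotopic to a concatenation of at most $C\ell(x)$ arcs of edges, for a fixed $C$. Since $\|h_s\|\to\infty$, Lemma \ref{L:dominate} applies with the measures $C\ell(x)\,m_{h_s}$. So any sequence of such curves $h_sx$ with $s\to\infty$ converges to $\mu$. In particular the concatenation is an infinite path, and it has the required property.
\end{proof}

\end{document}
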